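\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\Ab}{\mathbf A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}

\title[Torsion cohomology of hyperbolic manifolds]{On the torsion cohomology and the topology of congruence hyperbolic manifolds: the quaternionic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from Boyer's theorems on the Lubin--Tate tower, we show that in each degree $i<n$ the mod $\ell$ cohomology of the congruence quotients of quaternionic hyperbolic $n$-space, compact or not, has rank at most $i$ in the sense of Howe at almost every finite place. It follows that in principal congruence towers, away from the level, the mod $\ell$ Betti numbers and the logarithm of the torsion grow at most like $\mathrm{vol}^{2i/(2n+3)+\varepsilon}$. We also obtain, for torsion classes of maximal rank, a Lefschetz property for restriction to ball quotients.
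\end{abstract}
\maketitle

\section{Introduction}

This note concerns the quotients $\Gamma\backslash X$, where $X$ is the symmetric space of $\Sp(n,1)$, $n\ge2$, and $\Gamma$ is a congruence subgroup. Bergeron and Clozel \cite{BC}, continuing \cite{BCInv}, show that the small eigenvalues of these manifolds, and of their complex analogues, are integers, and deduce Lefschetz properties in the complex case. Behind their results lies the fact that forms of low degree and small eigenvalue generate very non-tempered representations. This comes from Matsushima's formula and the trace formula, neither of which sees torsion. We prove here a counterpart for cohomology with finite coefficients.

Let $F$ be a totally real field, $B$ a totally definite quaternion algebra over $F$, and $(V,h)$ a Hermitian space over $B$ of dimension $m=n+1$, of signature $(n,1)$ at a real place $v_0$ and positive definite at the others. Let $G$ be its unitary group. Call a finite place $v$ \emph{good} if its residue characteristic $p$ is at least $5$ and unramified in $F$, and $B$ splits at every place above $p$. Then $G_v=G(F_v)$ is $\Sp_{2m}(F_v)$. For a prime $\ell\ne p$ and a compact open subgroup $K^v\subset G(\Ab_f^v)$, set
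\[
\cH^i=\varinjlim_{K_v}H^i\big(G(F)\backslash X\times G(\Ab_f)/K^vK_v,\ \overline\FF_\ell\big).
\]
This is a smooth representation of $G_v$. The unipotent radical $S$ of the Siegel parabolic subgroup is the group of symmetric $m\times m$ matrices, and its characters $\psi_\beta$ are indexed by symmetric matrices $\beta$. Following Howe \cite{HoweRank}, we say that a smooth representation $\pi$ of $G_v$ has \emph{rank at most $r$} if its twisted coinvariants $\pi_{S,\psi_\beta}$ vanish whenever $\operatorname{rank}\beta>r$.

\begin{thm}\label{main}
Let $v$ be a good place, $\ell\neq p$ and $i<n$. For every $K^v$, the representation $\cH^i$ has rank at most $i$, and it has no Whittaker functional.
\end{thm}

No condition is imposed on $\ell$ beyond $\ell\ne p$, and none on the Hecke eigenvalues. One should not expect a better bound in even degree: the theta lifts that produce classes of degree $i=2j$ in characteristic zero \cite{Li} come from forms of $\mathrm O(2j)$.

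In \S\ref{top} we draw the topological consequences. Fix a torsion-free congruence subgroup $\Gamma\subset G(F)$ and a $\Gamma$-stable $\cO_F$-lattice in $V$, and let $\Gamma(\fa)$ be the principal congruence subgroup of $\Gamma$ of level $\fa\subset\cO_F$. For $\Gamma'\subset\Gamma$ of finite index put
\[
\tau_i(\Gamma';\fa)=\sup_{\ell\nmid \Nm\fa}\dim H_i(\Gamma',\FF_\ell)+\log\big|H_i(\Gamma',\ZZ[1/\Nm\fa])_{\rm tors}\big| .
\]

\begin{thm}\label{growth}
There is an integer $D\geq 1$, depending on $\Gamma$ and the lattice, such that the following holds for $i<n$, $\varepsilon>0$ and $\fa$ prime to $D$.
\begin{enumerate}
\item For fixed $\fa$ and $k\to\infty$,
\[
\tau_i(\Gamma(\fa^k);\fa)\ll[\Gamma:\Gamma(\fa^k)]^{\frac{2i}{2n+3}+\varepsilon}.
\]
\item Uniformly in $\fa$ and in $\fb$ prime to $\fa$,
\[
\tau_i(\Gamma(\fa\fb);\fa)\ll[\Gamma:\Gamma(\fa\fb)]\;\Nm\fa^{-\frac{(n+1-i)(n+2-i)}2+\varepsilon}.
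\]
\end{enumerate}
\end{thm}

The conjecture of Bergeron and Venkatesh \cite{BV} predicts that the logarithm of the torsion is $o(\mathrm{vol})$. Sublinear bounds are known in low degrees for lattices of higher rank \cite{ABFG,Fraczyk,Slutsky}. For real hyperbolic manifolds, Chen \cite{Chen} has recently obtained them for mod $\ell$ Betti numbers along covers that need not be congruence. His argument requires many homomorphisms to $\ZZ$, which property (T) excludes here, and I know of no published sublinear bound for $\Sp(n,1)$. For comparison, the exponent that Sarnak and Xue \cite{SX} predict for the \emph{rational} Betti numbers is $i/(2n+1)$.

For Shimura varieties, the vanishing of generic torsion cohomology below the middle degree is due to Caraiani and Scholze \cite{CS} and to Boyer \cite{BoyerTors}; see also \cite{Koshikawa,HamannLee}. In \S\ref{unit} we put Boyer's results in the form we need for ball quotients. A quaternionic hyperbolic manifold is not an algebraic variety, and the new step, in \S\ref{quat}, carries the vanishing over from the ball quotients it contains. The idea of restricting to subgroups is that of Burger and Sarnak \cite{BS} and of Harris and Li \cite{HL}, but their equidistribution argument has no meaning mod $\ell$. We replace it by a chain complex in which each $j$-cell carries a ball quotient of dimension $i+1-j$. The complex is built over local rings, in the manner of Suslin's universal homotopies \cite{Suslin}. The key point is that this allows us to put all the ball quotients, as nearly as we like, in one fixed $v$-adic position. A single Whittaker condition then applies to all of them.

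The results are unconditional. They fall short of what one expects in three respects: they cover the degrees $i<n$, whereas the middle degree is $2n$; the exponent in Theorem \ref{growth}(1) is about twice the predicted one; and Theorem \ref{main} says nothing when $\ell=p$.

\section{Vanishing results: unitary groups}\label{unit}

Fix a good place $v$, with ring of integers $\cO$, maximal ideal $\fp=p\cO$ and residue field of order $q$. Put $\Lambda=\overline\FF_\ell$. We write $\GL_r$ for $\GL_r(F_v)$ and embed it in the top left corner of $\GL_{r+1}$. Let $N_r$ be the upper unipotent subgroup, and let $P_r=\GL_{r-1}\ltimes U_r$, with $U_r\cong F_v^{r-1}$, be the group of matrices with last row $(0,\dots,0,1)$.

Let $\psi$ be a character of $F_v$ that is trivial on $\fp$ but not on $\cO$. It defines the character $\psi(\sum u_{a,a+1})$ of $N_r$. A smooth representation $\pi$ of $P_r$, or of $\GL_r$, is \emph{generic} if $\pi_{N_r,\psi}\ne0$; this does not depend on $\psi$. Set
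\[
J_r=\{g\in P_r(\cO): g\bmod\fp\text{ is upper unipotent}\},\qquad
\chi(g)=\psi\Big(\sum_a g_{a,a+1}\Big).
\]
Thus $1=J_1\subset J_2\subset\cdots$ are pro-$p$ groups with compatible characters $\chi$. Note that $\chi^{-1}$ has the same form, with $\psi^{-1}$ in place of $\psi$.

\begin{lem}\label{type}
A smooth representation $\pi$ of $P_r$ over an algebraically closed field of characteristic $\ne p$ is generic if and only if it contains a non-zero vector on which $J_r$ acts by $\chi$.
\end{lem}

\begin{proof}
A generic $\pi$ contains the compactly induced representation $\mathrm{ind}_{N_r}^{P_r}\psi$ (\cite[\S3]{BZ}, \cite[III.1]{Vigneras}). In it, the function $ug\mapsto\psi(u)\chi(g)$, supported on $N_rJ_r$, is a vector as required.

Conversely, let $w$ be such a vector. The case $r=1$ is trivial. For $r>1$, the vector $w$ has non-zero image in $\pi_{U_r,\eta}$ for some character $\eta(u)=\psi(y\cdot u)$. Necessarily $y\equiv(0,\dots,0,1)\bmod\fp$. The group $1+\fp M_{r-1}(\cO)$ fixes $w$ and is transitive on these $y$, so we may take $y=(0,\dots,0,1)$. Then $\pi_{U_r,\eta}$ is a representation of $P_{r-1}$ with a non-zero $(J_{r-1},\chi)$-vector, and we conclude by induction.
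\end{proof}

Let $E$ be a CM quadratic extension of $F$ in which all places above $p$ split. Let $L$ be a Hermitian space over $E$ of dimension $r\ge2$, of signature $(r-1,1)$ at $v_0$ and definite at the other real places. Identify $\U(L)(F_v)$ with $\GL_r$ by any choice of basis. For $k\geq1$ and a compact open subgroup $K_L^v\subset\U(L)(\Ab_f^v)$, put
\[
\Delta=\U(L)(F)\cap K_L^v\cdot J_r\,(1+\fp^kM_r(\cO)).
\]
Extending $\chi$ trivially on $1+\fp^kM_r(\cO)$, we regard it as a character $\Delta\to\Lambda^\times$. The next theorem is a variant of the argument of \cite{BoyerTors}.

\begin{thm}\label{ball}
We have $H^a(\Delta,\chi)=0$ for $a\le r-2$.
\end{thm}

\begin{proof}
By the Hochschild--Serre spectral sequence we may shrink $K_L^v$. We use the PEL Shimura variety attached to $L$ in \cite[\S\S3--4]{RSZ}, whose geometric components are ball quotients for $\U(L)$. Choose one place of $E$ above each $p$-adic place of $F$. Choose an isomorphism $\CC\cong\overline\QQ_p$ under which $v_0$ induces $v$, and take as CM type the embeddings that induce the chosen places. With maximal level at $v$, the variety then has a smooth model of relative dimension $r-1$. The part of the universal $p$-divisible group at the chosen place above $v$ is a one-dimensional $\cO$-module of height $r$. The parts at the other chosen places are \'etale, so the level there may be arbitrary.

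Let $M$ be the geometric special fibre, and $f$ the $\GL_r(\cO/\fp^k)$-cover of the generic fibre. We use three facts. The first two describe the geometry of Harris and Taylor. Their proofs rest on the Serre--Tate theorem and Drinfeld's deformation theory, and do not involve the global restrictions that \cite{HT} places on the unitary group.

\begin{itemize}
\item[(a)] The locus $M_e$ where the $\cO$-module has \'etale height $e$, $0\le e\le r-1$, is smooth of pure dimension $e$ \cite[III.4]{HT}. If $F\ne\QQ$, the model is proper and each $M_e$ is affine, being the non-vanishing locus of a Hasse invariant on its closure \cite{Ito,GK}.

\item[(b)] The nearby cycle sheaf $R^a\Psi(f_*\Lambda)$ is lisse on $M_e$. As a representation of $\GL_r(\cO)$, its stalk is parabolically induced from
\[
H^a(\mathrm{LT}_{r-e,k},\Lambda)\otimes\Lambda[\GL_e(\cO/\fp^k)],
\]
where $\mathrm{LT}_{d,k}$ is the geometric generic fibre of the deformation space, with Drinfeld level $\fp^k$, of the formal $\cO$-module of height $d$ \cite[II.2, IV.2]{HT}.

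\item[(c)] Let $\mathcal U_d^a$ be the $\overline\ZZ_\ell$-cohomology in degree $a$ of the Lubin--Tate tower of height $d$, taken modulo $p^\ZZ$. It is a smooth representation of $\GL_d$. It is torsion-free \cite{BoyerFree}, and for $a\ne d-1$ the representation $\mathcal U^a_d[1/\ell]$ is a direct sum of representations of finite length with no generic constituent \cite[Th\'eor\`eme 2.3.5]{BoyerInv}.
\end{itemize}

Let $\mathcal K$ be the $(J_r,\chi)$-isotypic summand of $R\Psi(f_*\Lambda)$. For $a\ne r-1-e$, let $\Pi$ be the representation of $\GL_r$ parabolically induced from $\mathcal U^a_{r-e}\otimes C_c^\infty(\GL_e,\overline\ZZ_\ell)$. By (c) it is torsion-free, and $\Pi[1/\ell]$ is not generic \cite[\S4]{BZ}. By Lemma \ref{type}, the idempotent attached to $J_r$ and the lift of $\chi$ kills $\Pi$. The stalk in (b) is a direct summand of $\Pi\otimes\Lambda$ as a $\GL_r(\cO)$-module. Hence $\mathcal K|_{M_e}$ is a lisse sheaf placed in degree $r-1-e$.

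If $F\ne\QQ$, Artin's vanishing theorem and (a) now give $H^a_c(M_e,\mathcal K)=0$ for $a<r-1$ and all $e$. So $H^a(M,\mathcal K)=0$ for $a<r-1$. By proper base change, this group is the $(J_r,\chi)$-isotypic part of the cohomology of the generic fibre at level $\fp^k$. It contains $H^a(\Delta,\chi^{-1})$ as a direct summand. Since $\psi$ was arbitrary, the theorem follows.

If $F=\QQ$, nearby cycles still compute the cohomology of the generic fibre, by Lan and Stroh \cite{LS}. The strata with $e<r-1$ are still affine, and their union $Z$ is proper. The complement $M^*$ of $Z$ in the minimal compactification is the non-vanishing locus of the Hasse invariant, so it is affine. The open stratum contributes $H^a_c(M^*,R\iota_*\mathcal K)$, where $\iota:M_{r-1}\to M^*$ is the inclusion. As $R\iota_*$ is left exact for the perverse $t$-structure, this group vanishes for $a<r-1$, again by Artin's theorem.
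\end{proof}

\section{Topological applications}\label{top}

In this section we grant Theorem \ref{main} and deduce Theorem \ref{growth}. The principle is that a representation of small rank can only involve a small part of the regular representation of a deck group. We bound torsion by Hadamard's inequality, as Gabber and Soul\'e do \cite{Soule}.

Fix a finite simplicial complex homotopy equivalent to $\Gamma\backslash X$, and let $c$ be its number of simplices.

\begin{lem}\label{had}
Let $\Gamma'$ be normal of index $\nu$ in $\Gamma$, let $Q$ be a subgroup of $\Gamma/\Gamma'$, and let $N$ be an integer divisible by the primes dividing $|Q|$. Let $e\in\QQ[Q]$ be a central idempotent that acts as the identity on $H^i(\Gamma',\overline\FF_\ell)$ for all $\ell\nmid N$, and put $\delta=\dim(e\QQ[Q])/|Q|$. Then $\dim H_i(\Gamma',\FF_\ell)\le c\delta\nu$ for $\ell\nmid N$, and
\[
\log|H_i(\Gamma',\ZZ[1/N])_{\rm tors}|\le c\delta\nu\log\big((i+2)|Q|\big).
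\]
\end{lem}

\begin{proof}
We have $|Q|e\in\ZZ[Q]$. Being rational and central, $e$ is invariant under $g\mapsto g^{-1}$. So $e$ is the identity on $H_i(\Gamma',\FF_\ell)$ for $\ell\nmid N$, and therefore on the finitely generated module $H_i(\Gamma',\ZZ[1/N])$.

Let $C$ be the chain complex of the cover, over $\ZZ[1/N]$. It is free over $Q$, so each term of $eC$ has rank at most $c\delta\nu$. This gives the first bound. The torsion of $H_i(eC)$ embeds in the torsion of the cokernel of the integer matrix $|Q|e\,\partial_{i+1}$. This matrix has rank $\rho\le c\delta\nu$. Since $e$ is an orthogonal projection, its columns have length at most $(i+2)|Q|$. The order of the torsion divides each minor of size $\rho$, and Hadamard's inequality gives the second bound.
\end{proof}

The \emph{invariants} of a symmetric bilinear form over $\cO$ are the valuations $a_1\le a_2\le\cdots\leq\infty$ of its elementary divisors. We say that the form has rank at most $i$ modulo $\fp^k$ if $a_{i+1}\ge k$. A form on $(\cO/\fp^k)^d$ with this property factors through a free quotient of rank $i$. The number of such forms is therefore at most
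\begin{equation}\label{count}
4\,q^{k\,(i(d-i)+i(i+1)/2)}.
\end{equation}

\begin{lem}\label{lag}
Let $\xi$ be a symmetric bilinear form on the standard symplectic module $\cO^{2m}$, with invariants $a_1,\dots,a_{2m}$. There is a Lagrangian direct summand on which $\xi$ has invariants $a_1,\dots,a_m$.
\end{lem}

\begin{proof}
We may assume that $\xi\ne0$, that $a_1=0$ and that $m\ge2$. Write $\omega$ for the symplectic form, put $b=a_{2m}$, and choose a primitive vector $y$ with $\xi(y,\cdot)\equiv0\bmod\fp^b$. Since $q>3$, there is a vector $x$ for which $\xi(x,x)\,\omega(x,y)$ is a unit. The $\xi$-orthogonal $W$ of $x$ has invariants $a_2,\dots,a_{2m}$. The kernel $W'$ of $\omega(x,\cdot)$ on $W$ is unimodular symplectic of rank $2m-2$.

If $y'$ is the projection of $y$ to $W$, then $W=W'\oplus\cO y'$ and $\xi(y',W)\subset\fp^b$. So $W$ and $W'$ have the same invariants below $b$. If $b$ is finite, then $W'$ has at least $2m-3\geq m-1$ invariants $\le b$, because its Gram matrix is obtained from that of $W$ by deleting a row and a column. Hence the invariants of $W'$ begin with $a_2,\dots,a_m$. Apply induction to $W'$ and add $\cO x$.
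\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Choose $D$ so that each $v\nmid D$ is good, the closure of $\Gamma$ in $G(\Ab_f)$ has $\Sp_{2m}(\cO)$ as a direct factor, and level $\fp^k$ corresponds to the principal congruence subgroup $K(k)$ of $\Sp_{2m}(\cO)$. Suppose that $\fp^k$, $k\geq 1$, exactly divides the level. As $K(k)$ is a pro-$p$ group, the cohomology at that level embeds in $\cH^i$. A non-zero vector of $\cH^i$ has non-zero image in the $(S,\psi_\beta)$-coinvariants for some $\beta$. Theorem \ref{main} therefore gives:

\begin{itemize}
\item[$(*)$] A character of a compact open subgroup of $S$ that occurs in $\cH^i$ is the restriction of some $\psi_\beta$ with $\operatorname{rank}\beta\le i$.
\end{itemize}
The same holds for the conjugates of $S$.

For (2), let $Q$ be the product of the groups $S(\cO/\fp^k)$ over the prime powers $\fp^k$ exactly dividing $\fa$. The characters of $S(\cO/\fp^k)$ are the symmetric forms on $(\cO/\fp^k)^m$. Let $e$ be the idempotent of the set of characters that have rank at most $i$ at each $\fp$. This set is Galois stable, so $e$ is rational. By $(*)$, Lemma \ref{had} applies with $N=\Nm\fa$. By \eqref{count} we have $\delta\ll\Nm\fa^{-(m-i)(m-i+1)/2+\varepsilon}$, which proves (2).

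For (1), let $Q$ be the product of the groups $K(1)/K(k_\fp)$, where $\fp^{k_\fp}$ exactly divides $\fa^k$. The group $K(1)$ is uniform, so Kirillov's theory applies \cite{HoweK,BoS}. The irreducible characters of $K(1)/K(k_\fp)$ correspond to the orbits $\Omega$ of $K(1)$ on the characters of the Lie ring $\fp\,\mathfrak{sp}_{2m}(\cO)/\fp^{k_\fp}\mathfrak{sp}_{2m}(\cO)$, by the formula
\[
\exp x\longmapsto|\Omega|^{-1/2}\sum_{\xi\in\Omega}\xi(x).
\]
Since $\mathfrak{sp}_{2m}(\cO)=\mathrm{Sym}^2\cO^{2m}$, we may view $\xi$ as a symmetric form on $\cO^{2m}$ modulo $\fp^{k_\fp-1}$. Let $Y$ be a Lagrangian summand. The formula shows that the character $\xi|_Y$ of $\exp(\fp\,\mathrm{Sym}^2Y)$ occurs in the representation attached to $\Omega$. Reduction mod $\ell$ does not change the representation theory of a $p$-group. So if this representation occurs in $\cH^i$, then $\xi|_Y$ has rank at most $i$ for every $Y$, by $(*)$. By Lemma \ref{lag}, $\xi$ itself has rank at most $i$.

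Let $e$ be the central idempotent of the representations whose orbits have rank at most $i$ at each $\fp$. It is rational, and Lemma \ref{had} applies. The dimension of $e\QQ[Q]$ is the total number of elements of these orbits. By \eqref{count} with $d=2m$, it is $O(\Nm\fa^{2mik})$. Finally $\nu/|Q|$ is bounded and $\nu\asymp\Nm\fa^{m(2m+1)k}$. Thus $\delta\nu\ll\nu^{2i/(2m+1)}$, which proves (1).
\end{proof}

Applying (2) with $\fa$ a power of each of two primes in turn, we control all the torsion.

\begin{cor}
Let $N$ be an integer with two distinct prime factors not dividing $D$. There is $\eta>0$ such that, for $i<n$ and every prime $\ell$,
\[
\dim H_i(\Gamma(N^k),\FF_\ell)+\log|H_i(\Gamma(N^k),\ZZ)_{\rm tors}|\ll[\Gamma:\Gamma(N^k)]^{1-\eta}.
\]
\end{cor}

If $\Gamma\backslash X$ is compact, Poincar\'e duality gives the same bounds in degrees greater than $3n$.

The proof of Theorem \ref{main} also yields a Lefschetz property with finite coefficients. Unlike the rational theorem for ball quotients in \cite[\S3]{BC}, it only concerns classes of the largest possible rank. It is proved in \S\ref{global}.

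\begin{thm}\label{lef}
Let $1\le i<n$ and $\alpha\in H^i(\Gamma\backslash X,\overline\FF_\ell)$. Suppose that, at some good place $v\nmid\ell$, the representation of $G_v$ generated by $\alpha$ has rank exactly $i$. Then $\alpha$ has non-zero restriction to an immersed, totally geodesic ball quotient of finite volume and of complex dimension $i+1$.
\end{thm}

\section{Vanishing results: the quaternionic case}\label{quat}

We shall prove the following statement, in which $\GL_{i+2}$ is embedded in the Siegel Levi subgroup $\GL_m$ of $G_v$.

\begin{thm}\label{whit}
For $i<n$, the restriction of $\cH^i$ to $\GL_{i+2}$ is not generic.
\end{thm}

\subsection{}
Let us first see why this implies Theorem \ref{main}. A Whittaker functional for $G_v$ is also one for $\GL_{i+2}$, so there is none. The bound on the rank follows from the next lemma, with $r=i+2$.

\begin{lem}\label{rank}
Let $2\le r\le m$. A smooth representation $\pi$ of $G_v$ over $\Lambda$ whose restriction to $\GL_r$ is not generic has rank at most $r-2$.
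\end{lem}

\begin{proof}
Let $S_r$ be the group of symmetric $r\times r$ matrices. We take it in the lower triangular Siegel radical, a conjugate of $S$, so that $g\in\GL_r$ acts by $b\mapsto{}^tg^{-1}bg^{-1}$. A character of rank at least $r-1$ can be diagonalized. So it suffices to prove the following: if $\pi$ is a smooth representation of $\GL_r\ltimes S_r$ with $\pi_{S_r,\psi_\beta}\ne0$, where $\beta=\mathrm{diag}(\beta_1,\dots,\beta_r)$ and $\beta_2\cdots\beta_r\ne0$, then $\pi$ is generic. This is trivial for $r=1$, and we argue by induction.

Write $b=\left(\begin{smallmatrix}b'&y\\{}^ty&z\end{smallmatrix}\right)$, and let $Y$ and $Z$ be the subgroups with coordinates $y$ and $z$. An element $x\in U_r$ acts on $YZ$ by $(y,z)\mapsto(y,z-2x\cdot y)$. As $\beta_r\ne0$, the group $U_r$ is simply transitive on the characters of $YZ$ that agree with $\psi_\beta$ on $Z$. Hence, as representations of $P_r$,
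\[
\pi_{Z,\psi_\beta}\cong\mathrm{ind}_{\GL_{r-1}}^{P_r}\pi'=C_c^\infty(U_r)\otimes\pi',\qquad\pi'=\pi_{YZ,\psi_\beta}.
\]
The $(U_r,\psi)$-coinvariants of this space are isomorphic to $\pi'$ as a representation of $N_{r-1}$. Now $\pi'$ is a representation of $\GL_{r-1}\ltimes S_{r-1}$ that satisfies the same hypothesis. So $\pi'$ is generic, and therefore $\pi$ is generic.
\end{proof}

\subsection{}\label{setup}
We now describe the ball quotients. Choose a CM quadratic extension $E/F$ that is split at the places above $p$ and non-split at the places where $B$ ramifies. Then $E$ embeds in $B$, and $B=E\oplus\mathbf jE$ with $\mathbf ja=\bar a\mathbf j$ for $a\in E$. View $V$ as a right $E$-vector space of dimension $2m$, and write
\[
h=h_E+\mathbf j\,\omega .
\]
The form $h_E$ is Hermitian, and $\omega$ is $E$-bilinear, alternating and non-degenerate. Let $\mathbf S=\Sp(V,\omega)$, a split group over $E$. We have $G(F)\subset\mathbf S(E)$. From now on, \emph{isotropic} means totally isotropic for $\omega$.

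Let $L\subset V$ be an isotropic $E$-subspace on which $h=h_E$ is non-degenerate. Then $V=LB\oplus(LB)^\perp$, and the stabilizer of $L$ in $G$ is $\U(L)\times\U((LB)^\perp)$. If $L'\supset L$ is isotropic, the $h_E$-orthogonal of $L$ in $L'$ lies in $(LB)^\perp$. Consequently
\begin{equation}\label{fix}
\U(L)\text{ stabilizes every isotropic subspace containing }L.
\end{equation}

Fix an orthogonal $B$-basis $e_1,\dots,e_m$ of $V$, with $e_1$ negative at $v_0$. Put $L_r=e_1E+\dots+e_rE$. We identify $G_v$ with $\Sp_{2m}(F_v)$ in such a way that $\U(L_r)(F_v)$ is the standard subgroup $\GL_r$ for every $r$. As before, $K(k)$ is the principal congruence subgroup of level $\fp^k$ in $\Sp_{2m}(\cO)$.

Fix $k\ge1$. We call an isotropic subspace $L$ of dimension $r$ \emph{admissible} if
\begin{itemize}
\item[(i)] $h$ has signature $(r-1,1)$ on $L$ at $v_0$, and
\item[(ii)] $L\otimes F_v=\kappa(L_r\otimes F_v)$ for some $\kappa\in K(k)$.
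\end{itemize}
Over $F$, the Grassmannian of isotropic $r$-planes has dimension $4mr-3r^2+r$. This is also the dimension of $G/(\U(L_r)\times\U((L_rB)^\perp))$. So the $K(k)$-orbit of $L_r$ is open, and \emph{every isotropic $r$-plane sufficiently close to $L_r$ at $v_0$ and at $v$ is admissible}.

For $1\le r\le m$ put
\[
\Gamma_r=G(F)\cap K^v\cdot J_rK(k).
\]
These groups increase with $r$ and carry the character $\chi$, extended trivially on $K(k)$. The group $\Gamma_1$ is torsion-free, and it is normal of $p$-power index in $\Gamma_r$. Since $J_r$ normalizes $K(k)$ and stabilizes $L_{r'}\otimes F_v$ for $r'\ge r$, the group $\Gamma_r$ permutes the admissible subspaces of dimension at least $r$.

\subsection{}
Fix $i<n$ and put $t=i+2\le m$. Let $A$ be a local $E$-algebra with residue field $E$. For $0\le j\le i$, let $T_j(A)$ be the order complex of the poset of isotropic direct summands of $V\otimes_EA$ whose rank lies between $t-j$ and $t$. It has dimension $j$. The next lemma uses the familiar contraction of a symplectic building.

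\begin{lem}\label{cone}
For $1\leq j\le i$, every reduced cycle of $T_{j-1}(A)$ is a boundary in $T_j(A)$.
\end{lem}

\begin{proof}
The cycle lies in a finite subposet $\Sigma$. Choose an isotropic flag $0=W_0\subset W_1\subset\dots\subset W_t\subset V$, with $\dim W_a=a$, in general position with respect to $\Sigma$. By this we mean that, for each $L\in\Sigma$, the reduction of $L$ meets $W_t$ trivially and its pairing with each $W_a$ has maximal rank. These are finitely many non-empty open conditions on an irreducible variety with dense rational points, so such a flag exists.

Extend the $W_a$ to $A$. If $L\in\Sigma$ has rank $r$, then $L\cap W_a^{\perp}$ (the orthogonal being taken for $\omega$) is a direct summand of rank $\max(r-a,0)$. Thus
\[
f_a(L)=(L\cap W_a^\perp)\oplus W_a,\qquad g_a(L)=(L\cap W_a^\perp)\oplus W_{a-1}
\]
are isotropic direct summands, of ranks $\max(r,a)$ and $\max(r,a)-1$. They define order-preserving maps $\Sigma\to T_j(A)$ with $f_{a-1}\ge g_a\le f_a$. So the inclusion $f_0$ is homotopic to the constant map $f_t$.
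\end{proof}

\begin{lem}\label{univ}
For $0\le j\le i$ there is a left-invariant Zariski neighbourhood of the diagonal in $\mathbf S^{j+1}$, and for each of its $E$-points a $j$-chain $c_j(\gamma_0,\dots,\gamma_j)$ of $T_j(E)$, with the following properties.
\begin{enumerate}
\item $c_j(\gamma\gamma_0,\dots,\gamma\gamma_j)=\gamma\,c_j(\gamma_0,\dots,\gamma_j)$, and $c_0(\gamma_0)$ is a vertex.
\item $\partial c_j(\gamma_0,\dots,\gamma_j)=\sum_a(-1)^ac_{j-1}(\gamma_0,\dots,\widehat{\gamma_a},\dots,\gamma_j)$.
\item If $\gamma_1,\dots,\gamma_j\in G(F)$ are close enough to $1$ at $v_0$ and at $v$, then $c_j(1,\gamma_1,\dots,\gamma_j)$ is defined and involves only admissible subspaces.
\end{enumerate}
\end{lem}

\begin{proof}
We first define $c_j(\gamma_0,\dots,\gamma_j)$ as a chain of $T_j(A)$, functorially in $A$, for elements $\gamma_a\in\mathbf S(A)$ that all have the same reduction. Put $c_0(\gamma_0)=\gamma_0(L_t\otimes A)$. Suppose that $c_{j-1}$ has been constructed. Let $A_j$ be the local ring of $\mathbf S^j$ at $(1,\dots,1)$, with its universal points $\gamma_1,\dots,\gamma_j$, and put $\gamma_0=1$. The right-hand side of (2) is a reduced cycle of $T_{j-1}(A_j)$. By Lemma \ref{cone} it is the boundary of a chain of $T_j(A_j)$. Base change and (1) then define $c_j$ for every $A$.

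The universal chain involves finitely many summands and finitely many relations between them. It therefore spreads out to a Zariski neighbourhood of $(1,\dots,1)$. Evaluating at $E$-points, we obtain chains that satisfy (1) and (2). Each is a fixed integer combination of flags that depend regularly on the $\gamma_a$.

It remains to arrange (3). Let $\Sigma$ be the finite set of subspaces that occur in these flags at the points $(1,\dots,1)$. For $g\in\mathbf S(E)$, the chains $c_j(\gamma_0g,\dots,\gamma_jg)$ still satisfy (1) and (2), and for them $\Sigma$ is replaced by $g\Sigma$. By continuity and \S\ref{setup}, it suffices to find $g$ such that $gL$ is very close to $L_{\dim L}$, for all $L\in\Sigma$, at the three places of $E$ above $v_0$ and $v$.

By weak approximation we may treat one place $w$ at a time. Take a symplectic basis $x_1,\dots,x_{2m}$ of $V\otimes E_w$, with $x_a$ paired to $x_{2m+1-a}$, whose first $r$ vectors span $L_r$ for $r\le m$. Let $d\in\mathbf S(E_w)$ be diagonal, with entries of strictly decreasing absolute value. For $\gamma$ in a dense open subset of $\mathbf S$ and each $L\in\Sigma$, of dimension $r$ say, the plane $\gamma L$ is transverse to $\langle x_{r+1},\dots,x_{2m}\rangle$. Then $d^N\gamma L$ tends to $L_r$ as $N\to\infty$, and $g=d^N\gamma$ will do for large $N$.
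\end{proof}

\subsection{}
Let $D_j$ be the space of $\Lambda$-valued $j$-chains of $T_j(E)$ that involve only admissible subspaces and, if $j\ge1$, have their boundary in $T_{j-1}(E)$. Then
\[
D_{\le j}=(D_j\to\dots\to D_0)
\]
is a complex of $\Gamma_{t-j}$-modules, with an augmentation to $\Lambda$.

\begin{lem}\label{ext}
For $0\le j\le i$ we have $\mathrm{Ext}^{i-j}_{\Gamma_{t-j}}(D_j,\chi)=0$.
\end{lem}

\begin{proof}
Put $r=t-j\geq 2$, so that $i-j=r-2$. A $j$-simplex of $T_j(E)$ is a flag whose smallest term has dimension $r$. The condition on the boundary says that the faces which retain this term cancel. It can therefore be checked separately for each smallest term. So $D_j=\bigoplus_LD_{j,L}$, where $L$ runs over the admissible $r$-planes. By Shapiro's lemma, the group in question is a product of groups
\[
H^{r-2}\big(\mathrm{Stab}_{\Gamma_r}(L),\mathrm{Hom}(D_{j,L},\chi)\big).
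\]

The subgroup $\Delta=\Gamma_r\cap\U(L)(F)$ is normal in the stabilizer, and it acts trivially on $D_{j,L}$ by \eqref{fix}. By Hochschild--Serre it suffices to show that $H^a(\Delta,\chi)=0$ for $a\le r-2$. Let $\kappa\in K(k)$ be as in (ii). It normalizes $J_rK(k)$ and preserves $\chi$, so
\[
J_rK(k)\cap\U(L)(F_v)=\kappa\,J_r(1+\fp^kM_r(\cO))\,\kappa^{-1}.
\]
Together with (i), this puts $(\Delta,\chi)$ in the situation of Theorem \ref{ball}.
\end{proof}

\subsection{Completion of the global argument}\label{global}
Let $\mathcal N\subset\cH^i$ be the space of classes which, for small $K_v$, restrict to zero on $\U(L)(F)\cap K^vK_v$ for every isotropic $t$-plane $L$ of signature $(t-1,1)$ at $v_0$. This may be tested at any pro-$p$ level $K_v$ that fixes the class. By strong approximation, each element of $G_v$ acts on a given class through conjugation by an element of $G(F)\cap K^v$. So $\mathcal N$ is a subrepresentation. We prove two assertions.

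\begin{itemize}
\item[(A)] $\cH^i$ has no non-zero $(J_t,\chi)$-vector.
\item[(B)] $\mathcal N$ has no non-zero $(J_{t-1},\chi)$-vector.
\end{itemize}

By Lemma \ref{type}, (A) is Theorem \ref{whit}. By Lemmas \ref{type} and \ref{rank}, (B) implies, for $i\geq1$, that $\mathcal N$ has rank at most $i-1$. This gives Theorem \ref{lef}.

We argue by induction on $i$, for all $\psi$ at once. Put $s=t$ in case (A) and $s=t-1$ in case (B). Since $J_{a+2}\subset J_s$ for $a<i$, the induction hypothesis gives:
\begin{equation}\label{lower}
\cH^a\text{ has no non-zero $(J_s,\chi^{\pm1})$-vector for }a<i.
\end{equation}
A given vector is fixed by some $K(k)$, and we use this $k$ in \S\ref{setup}. By strong approximation, and after replacing $\psi$ by $\psi^{-1}$, the vector is a class $\alpha\in H^i(\Gamma_s,\chi)$. We must show that $\alpha=0$.

\smallskip
\emph{First step: $\alpha$ vanishes on $D_{\le i}$.}
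Put $r_j=\min(s,t-j)$. Restriction and the augmentation send $\alpha$ to a class
\[
\alpha_j\in\mathrm{Ext}^i_{\Gamma_{r_j}}(D_{\le j},\chi).
\]
In case (A), $\alpha_0=0$ by Lemma \ref{ext}. In case (B) it suffices to check the vanishing of $\alpha_0$ on $\Gamma_1$, which has $p$-power index in $\Gamma_s$. That is, we must check that $\alpha$ vanishes on the stabilizer in $\Gamma_1$ of each admissible $t$-plane $L$. This stabilizer has finite image in the totally definite group $\U((LB)^\perp)$. The image is trivial, because the eigenvalues of its elements are roots of unity congruent to $1$ modulo $p$. So the stabilizer lies in $\U(L)$, and $\alpha_0=0$ by the definition of $\mathcal N$.

For $1\le j\le i$ we have $r_j=t-j$ and an exact sequence
\[
\mathrm{Ext}^{i-j}_{\Gamma_{t-j}}(D_j,\chi)\longrightarrow\mathrm{Ext}^i_{\Gamma_{t-j}}(D_{\le j},\chi)\longrightarrow\mathrm{Ext}^i_{\Gamma_{t-j}}(D_{\le j-1},\chi).
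\]
The first term is zero by Lemma \ref{ext}, and $\alpha_j$ maps to the restriction of $\alpha_{j-1}$. So all the $\alpha_j$ vanish. In particular, $\alpha$ has zero image in $\mathrm{Ext}^i_{\Gamma_1}(D_{\le i},\Lambda)$.

\smallskip
\emph{Second step: $\alpha$ vanishes on the frame bundle of a cover.}
Put $G_\infty=G(F_{v_0})$. Choose $k'\ge k$ and a symmetric neighbourhood $O$ of $1$ in $G_\infty$ such that Lemma \ref{univ}(3) applies to the elements of $G(F)$ in $O^3\times K(k')$. Put $\Gamma'=G(F)\cap K^vK(k')$.

Triangulate the manifold $\Gamma'\backslash G_\infty$, order the vertices, and lift the triangulation to $G_\infty$. We take it so fine that $x^{-1}y\in O$ for any two vertices $x,y$ of a simplex. By weak approximation, choose for each vertex $x$ an element $\gamma_x\in G(F)$ lying in $xO\times K(k')$. The group $\Gamma'$ acts freely and lies in $K(k')$, so we can arrange that $\gamma_{\gamma x}=\gamma\gamma_x$ for $\gamma\in\Gamma'$.

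To a simplex $(x_0,\dots,x_j)$ with $j\le i$ we attach the chain
\[
c_j(\gamma_{x_0},\dots,\gamma_{x_j})=\gamma_{x_0}\,c_j(1,\gamma_{x_0}^{-1}\gamma_{x_1},\dots,\gamma_{x_0}^{-1}\gamma_{x_j}).
\]
The elements $\gamma_{x_0}^{-1}\gamma_{x_a}$ lie in $O^3\times K(k')$, and $\gamma_{x_0}\in G(F)\cap K(k)$ preserves admissibility. By Lemma \ref{univ}, the chain lies in $D_j$. We obtain a $\Gamma'$-equivariant map of augmented complexes from the chains of the $i$-skeleton of $G_\infty$ to $D_{\le i}$. By the first step, the pull-back of $\alpha$ to the $i$-skeleton of $\Gamma'\backslash G_\infty$ is zero. Hence its pull-back to $H^i(\Gamma'\backslash G_\infty,\Lambda)$ is zero.

\smallskip
\emph{Third step.}
The map $\Gamma'\backslash G_\infty\to\Gamma'\backslash X$ is a principal bundle under the connected group $K_\infty=\Sp(n)\times\Sp(1)$. The finite $p$-group $J_sK(k')/K(k')$ acts on its Leray spectral sequence
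\[
E_2^{a,b}=H^a(\Gamma',\Lambda)\otimes H^b(K_\infty,\Lambda)
\]
through the first factor. Consider the isotypic part that contains $\alpha$. By \eqref{lower} it vanishes for $a<i$, so no differential hits $E^{i,0}$ in this part. The pull-back to $\Gamma'\backslash G_\infty$ is therefore injective on this part of $H^i(\Gamma',\Lambda)$. By the second step, $\alpha$ restricts to zero on $\Gamma'$. As $[\Gamma_s:\Gamma']$ is a power of $p$, we conclude that $\alpha=0$. This proves (A) and (B), and with them Theorems \ref{whit}, \ref{main} and \ref{lef}. \qed

\end{document}
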